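\documentclass{report}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{chapter}
\newtheorem{Theorem}{Theorem}[chapter]
\newtheorem{Proposition}{Proposition}[chapter]
\newtheorem{Lemma}{Lemma}[chapter]
\theoremstyle{definition}
\newtheorem{Hypothesis}{Hypothesis}[chapter]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Spectral inequalities, null controllability and its failure for parabolic equations with junctions of interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a parabolic equation whose diffusion matrix jumps across interfaces that may meet one another, and the boundary, along edges and at vertices. We prove two results. First, if the matrix is piecewise analytic, for instance constant on the cells of a polyhedral partition, then the equation is null controllable in any time, from any set of positive measure, at cost $Ce^{C/T}$. This holds in every dimension, with no condition on the angles or on the jumps. Second, the statement is false if analytic is replaced by $C^\infty$. We construct a uniformly elliptic medium in $\R^3$, made of three cells and smooth up to the boundary of each of them, which is not null controllable in any time, even if the control acts everywhere outside a thin tube around the common edge.
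\end{abstract}

\chapter{Introduction}

Diffusion in composites, polycrystals and fractured rocks is described by parabolic equations with discontinuous coefficients. The model problem is
\begin{equation}\label{linear}
\begin{cases}
u_t-\dv(A(x)\nabla u)=h\chi_\omega & \text{in }(0,T)\times\Omega,\\
u=0 & \text{on }(0,T)\times\partial\Omega,\\
u(0)=u_0\in L^2(\Omega).
\end{cases}
\end{equation}
It is \emph{null controllable} in time $T$ if for every $u_0$ some $h\in L^2((0,T)\times\Omega)$ gives $u(T)=0$. When $A$ and $\Omega$ are smooth, this holds for every $T>0$ and every nonempty open set $\omega$ (\cite{FI}, \cite{LR}).

Fragnelli and Mugnai \cite{FM} treat one-dimensional equations with a non smooth coefficient, which may also vanish at an interior point, and they stress that controllability with non smooth coefficients is only partly understood. In one dimension and for time independent coefficients much is known. Bounded measurable elliptic coefficients are covered by \cite{AE}, and large classes of degenerate ones by \cite{MRR}. For interior degeneracy see also \cite{CFM} and, in several dimensions, \cite{YGZ}.

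In higher dimension some regularity is necessary, since unique continuation can fail for H\"older coefficients (\cite{Pl}, \cite{KM}). The natural class for applications is that of \emph{piecewise smooth} coefficients. A scalar jump across one smooth interface was treated in \cite{DOP} under a monotonicity condition, which was removed in \cite{LRR1} and \cite{LRR2}. Carleman estimates for anisotropic jumps are proved in \cite{LL} and \cite{DFLVW}. In these papers the interfaces are smooth and disjoint, and the estimates do not reach points where an interface meets the boundary. Such points are allowed in \cite{BDL}, for stratified media. Corners of $\partial\Omega$ are allowed in \cite{AEWZ}, for the Laplacian.

However, a body made of several materials usually has \emph{junctions}, that is, edges and vertices where three or more cells meet. Unique continuation is not in question there, because one can go around a set of codimension two. The difficulty is to exclude solutions which concentrate on that set. As far as we know, in dimension $d\ge3$ this problem was open even for coefficients which are constant on the cells of a general polyhedral partition.

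To describe our setting, let $B\subset\R^d$ be a ball centred at $0$ and let $\ell_1,\dots,\ell_m$, $m\ge0$, be linear forms of norm one. A \emph{face} is a subset of $B$ obtained by prescribing the sign ($+$, $-$ or $0$) of every $\ell_i$. An open face is a \emph{chamber}. We consider two cases.

\begin{Hypothesis}\label{PS}
{\bf Piecewise smooth case (PS).} The set $\Omega\subset\R^d$, $d\ge2$, is bounded, open and connected. The matrix $A$ is real, symmetric, bounded and uniformly positive definite. For every $p\in\overline\Omega$ there are a real analytic diffeomorphism $\Phi$ of a neighbourhood $V$ of $p$ onto a ball $B$, with $\Phi(p)=0$, and forms $\ell_1,\dots,\ell_m$ such that:
\begin{itemize}
\item $\Phi(V\cap\Omega)$ is a union of faces;
\item on each chamber contained in $\Phi(V\cap\Omega)$, the matrix $A\circ\Phi^{-1}$ is the restriction of a $C^\infty$ function on $B$.
\end{itemize}
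\end{Hypothesis}

\begin{Hypothesis}\label{PA}
{\bf Piecewise analytic case (PA).} Hypothesis \ref{PS} holds with real analytic functions in place of $C^\infty$ ones.
\end{Hypothesis}

For example, (PA) holds if $\Omega$ is a polyhedron, not necessarily Lipschitz, divided into finitely many polyhedra on each of which $A$ is an arbitrary constant positive definite matrix.

The two cases have opposite answers. In the (PA) case we prove the Lebeau--Robbiano spectral inequality with the same exponent as for the Laplacian. It gives the observability inequality
\begin{equation}\label{obs}
\int_\Omega v^2(T,x)\,dx\le C_T\int_0^T\!\!\int_\omega v^2\,dx\,dt
\end{equation}
for solutions $v$ of \eqref{linear} with $h=0$, for every $\omega$ of positive measure and with $C_T=Ce^{C/T}$ (Theorem \ref{positive}). In the (PS) case we show that \eqref{obs} can fail for every $T$, already at a triple junction in $\R^3$ (Theorem \ref{negative}). The matrix in the counterexample is arbitrarily close, in the $C^\infty$ topology of each cell, to one satisfying (PA). Thus the known results for smooth anisotropic interfaces do not extend to junctions.

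For the positive result we use no Carleman estimate near the junctions. We show instead that solutions depend holomorphically on the exponent of the map $X\mapsto|X|^{-\theta}X$. This lets us cross $L$ dyadic scales in about $\log L$ steps, where a chain of balls needs about $L$ steps. The device is related to dilation analyticity \cite{AC} and to the parameter trick of \cite{An}.

For the negative result we use the fact that an anisotropic interface can multiply the decay rate of a solution by a fixed factor. This effect also underlies the necessary condition on Carleman weights in \cite{LL}. We design a junction at which the direction of decay spirals around the edge, so that the same interface is crossed again and again. Several ideas in the construction are classical. Absorbing the error of a superposition of waves into the coefficients goes back to the counterexamples to unique continuation (\cite{Pl}, \cite{AB}). Concentrating quasimodes were used against observability in \cite{CZ}. The combination of peaked functions with a quantitative Sard theorem comes from \cite{Do}.

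Chapter \ref{tools} collects the known results that we use. In Chapter \ref{edges} we prove the estimate near edges and vertices, and in Chapter \ref{control} we deduce observability and null controllability. Chapter \ref{counter} contains the counterexample, and Chapter \ref{final} some comments. A change of variables is postponed to the Appendix.

\chapter{Tools and preliminary results}\label{tools}

\section{Well-posedness and duality}

Let $\mathcal A$ be the self-adjoint operator in $L^2(\Omega)$ associated with the form $\int_\Omega A\nabla u\cdot\nabla v$ on $H^1_0(\Omega)$. It has an orthonormal basis of eigenfunctions $\phi_j$, with eigenvalues $\mu_j^2$, $\mu_j>0$. Problem \eqref{linear} is well posed in $C([0,T];L^2(\Omega))\cap L^2(0,T;H^1_0(\Omega))$, and its null controllability is equivalent to \eqref{obs}. We set
\[
\mathcal H_\mu:=\operatorname{span}\{\phi_j:\mu_j\le\mu\}.
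\]

\begin{Proposition}[\cite{LR}, \cite{LM}]\label{LRM}
If $\|f\|_{L^2(\Omega)}\le e^{C\mu}\|f\|_{L^2(\omega)}$ for all $\mu\ge2$ and $f\in\mathcal H_\mu$, then \eqref{obs} holds for every $T>0$ with $C_T=C'e^{C'/T}$.
\end{Proposition}

Assume (PS). A point of $\Omega$ is \emph{regular} if it has a chart with $m=0$, and \emph{simple} if it has a chart with $m\le1$. Almost every point is regular. The points which are not simple form a relatively closed set, contained in finitely many submanifolds of codimension two. Hence the simple points form a connected open set.

\section{Propagation of smallness}

\begin{Proposition}\label{small}
In each statement below, $C>0$ and $\gamma\in(0,1)$ do not depend on the function considered.
\begin{enumerate}
\item {\rm(\cite{CW}, based on \cite{DFLVW}.)} Let $\mathbf A$ be real, symmetric, bounded and uniformly elliptic in an open set $O\subset\R^n$. Suppose that near $X_0\in O$ it is Lipschitz on each side of a smooth hypersurface. Then $X_0$ has a neighbourhood $O'$ such that, for each ball $B\subset O'$, the solutions of $\dv(\mathbf A\nabla F)=0$ in $O$ satisfy
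\[
\|F\|_{L^2(O')}\le C\|F\|_{L^2(B)}^\gamma\|F\|_{L^2(O)}^{1-\gamma}.
\]
\item {\rm(\cite{LR}.)} Let $A$ be smooth near the closure of a ball $B_0\subset\R^d$, and let $O=(0,1)\times B_0$. There is a ball $B\subset O$ such that the solutions of $F_{ss}+\dv(A\nabla F)=0$ in $O$ with $F(0,\cdot)=0$ satisfy
\[
\|F\|_{L^2(B)}\le C\|F_s(0,\cdot)\|_{L^2(B_0)}^\gamma\|F\|_{H^1(O)}^{1-\gamma}.
\]
\item {\rm(\cite{Ve}; see also \cite{AEWZ}.)} Fix $L>0$ and a set $E\subset B_0$ of positive measure. If $|\partial^\beta f|\le M\beta!L^{|\beta|}$ on the doubled ball $2B_0$ for all $\beta$, then
\[
\sup_{B_0}|f|\le C\|f\|_{L^2(E)}^\gamma M^{1-\gamma}.
\]
\end{enumerate}
\end{Proposition}

\section{Two tools for the counterexample}

The first is a case of Yomdin's quantitative Sard theorem.

\begin{Proposition}[\cite{Yo}]\label{sard}
Let $F:[0,1]^3\to\R$ satisfy $\|F\|_{C^4}\le1$, and let $0<\epsilon<1$. Then $F(\{|\nabla F|\le\epsilon\})$ can be covered by $C\epsilon^{-3/4}$ intervals of length $\epsilon$, where $C$ is an absolute constant.
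\end{Proposition}

\begin{Lemma}\label{gauss}
Let $S\ge1$, let $H$ be holomorphic and bounded on $\{|s|<2S\}$, and let $Z\in\C$ with $|Z|\le S/4$. Then
\[
\Big|\int_{-S}^Se^{-s^2/2+sZ}H(s)\,ds\Big|\le Ce^{\Re(Z^2)/2}\sup|H|.
\]
\end{Lemma}

\begin{proof}
The exponent equals $Z^2/2-(s-Z)^2/2$. Move the segment to the line $\Im s=\Im Z$, where the Gaussian is real. The two vertical sides have length at most $S/4$, and on them $\Re (s-Z)^2\ge S^2/2$.
\end{proof}

\chapter{Estimate near edges and vertices in the piecewise analytic case}\label{edges}

In this chapter we show that a sum of eigenfunctions cannot concentrate too strongly on the interfaces and their junctions.

\begin{Theorem}\label{escape}
Assume Hypothesis \ref{PA}. There exist a compact set $\mathcal K\subset\Omega$ of regular points and $C>0$ such that
\[
\|f\|_{L^2(\Omega)}\le e^{C\mu}\max_{\mathcal K}|f|\qquad\text{for all }\mu\ge2,\ f\in\mathcal H_\mu.
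\]
\end{Theorem}

\section{Holomorphic dependence on the radial exponent}

Let $n\ge3$, let $\Gamma\subset\R^n$ be an open cone with vertex $0$, and set $G=\Gamma\cap B_1$. Let $\mathbf A$ be real and symmetric, with $\Lambda^{-1}\le\mathbf A\le\Lambda$ on $G$. We suppose that, up to a null set, $\Gamma$ is a finite disjoint union of open cones $\mathcal C$. We also suppose that on each $\mathcal C\cap B_1$ the matrix $\mathbf A$ is the restriction of a holomorphic function on $\{X\in\C^n:|X|<2\}$, bounded by $\Lambda$.

\begin{Lemma}\label{power}
There exist $\theta_0\in(0,1/2)$ and $C>0$, depending only on $n$ and $\Lambda$, with the following property. Let $F$ solve $\dv(\mathbf A\nabla F)=0$ in $G$ and be a limit in $H^1(G)$ of functions of $C_c^\infty(\Gamma)$. Let $B(X,\delta)\subset(\mathcal C\cap B_1)\setminus\{0\}$. Then
\[
\theta\longmapsto F(|X|^{-\theta}X),\qquad0\le\theta<\theta_0,
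\]
extends holomorphically to the disc $|\theta|<\theta_0$, where it is bounded by $C\delta^{-n/2}\|F\|_{H^1(G)}$.
\end{Lemma}

\begin{proof}
For $0\le\theta\le1/2$ the map $T_\theta X=|X|^{-\theta}X$ preserves $G$ and each $\mathcal C$, and fixes the unit sphere. If $Q$ is the orthogonal projection on $\R X$, then $DT_\theta=|X|^{-\theta}(I-\theta Q)$. Hence
\begin{equation}\label{change}
\int_G\mathbf A\nabla F\cdot\nabla\Psi=(1-\theta)\int_G|X|^{-(n-2)\theta}\,\mathbf A_\theta\nabla(F\circ T_\theta)\cdot\nabla(\Psi\circ T_\theta),
\end{equation}
where
\[
\mathbf A_\theta(X):=(I-\theta Q)^{-1}\mathbf A(|X|^{-\theta}X)(I-\theta Q)^{-1}.
\]
Since $|X|^{-\theta}\ge1$ on $G$, the same change of variables shows that composition with $T_\theta$ is bounded on $H^1(G)$.

We claim that $F\circ T_\theta-F\in H^1_0(G)$. If $F\in C_c^\infty(\Gamma\setminus\{0\})$, this function is Lipschitz and vanishes on $\partial G$. The general case follows by density, because a point has zero capacity.

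Now choose $\Psi\circ T_\theta=|X|^{(n-2)\theta}\psi$ in \eqref{change}, with $\psi\in C_c^\infty(G\setminus\{0\})$. We obtain $\mathfrak b_\theta(F\circ T_\theta,\psi)=0$, where
\[
\mathfrak b_\theta(v,\psi):=\int_G\mathbf A_\theta\nabla v\cdot\Big(\nabla\psi+(n-2)\theta\,\psi\frac{X}{|X|^2}\Big).
\]
For complex $|\theta|<1/2$ the vector $|X|^{-\theta}X$ lies in the complex unit ball. Thus $\mathbf A_\theta$ is defined, holomorphic in $\theta$ and uniformly bounded. By Hardy's inequality, $\mathfrak b_\theta$ is a bounded holomorphic family of bilinear forms on $H^1(G)\times H^1_0(G)$. In particular, the identity above holds for all $\psi\in H^1_0(G)$, and $\|\mathfrak b_\theta-\mathfrak b_0\|\le C|\theta|$.

The form $\mathfrak b_0$ is coercive on $H^1_0(G)$. By a Neumann series, for $|\theta|<\theta_0$ there is a unique $F_\theta\in F+H^1_0(G)$ with $\mathfrak b_\theta(F_\theta,\cdot)=0$. It is holomorphic in $\theta$, and $\|F_\theta\|_{H^1}\le C\|F\|_{H^1}$. By uniqueness, $F_\theta=F\circ T_\theta$ for $0\le\theta<\theta_0$.

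Finally, rescale $B(X,\delta/2)$ to the unit ball. If $\theta_0$ is small, $F_\theta$ solves there a strongly elliptic equation whose coefficients are bounded in every $C^k$, uniformly in $\theta$. Interior estimates give $|F_\theta(X)|\le C\delta^{-n/2}\|F_\theta\|_{L^2}$, together with a local $C^1$ bound. The latter shows that $F_\theta(X)$ is a uniform limit of averages of $F_\theta$, so it is holomorphic in $\theta$.
\end{proof}

\section{Proof of Theorem \ref{escape}}

Let $f=\sum c_j\phi_j\in\mathcal H_\mu$ have norm one, and set
\[
F(s,x):=\sum c_j\cosh(\mu_js)\phi_j(x),\qquad D(x):=\max\{0,-\log|f(x)|\}.
\]
Then $F_{ss}+\dv(A\nabla F)=0$ and $\|F\|_{H^1((-\rho,\rho)\times\Omega)}\le C\mu e^{\mu\rho}$ for $\rho\le1$.

In a chart, the equation keeps the form $\dv(\mathbf A\nabla F)=0$ in the $n=d+1$ variables $(s,x)$. After shrinking and dilating, we may assume that the chart is defined near $\overline B_2$, and that on each chamber $\mathbf A$ extends to a bounded holomorphic function on the complex ball of radius $2$. We fix finitely many charts such that the sets $\Phi^{-1}(B_{1/4})$ cover $\overline\Omega$. In each of them we add the constant function $\ell_{m+1}:=1$ to the list of forms, and we put
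\[
\delta(x):=\min_{i\le m+1}|\ell_i(x)|.
\]

The next lemma moves a lower bound for $|f|$ outwards along a ray.

\begin{Lemma}\label{ray}
Let $|x_0|\le1$ and $R\le1/4$. Suppose that $x_0$ lies on at least one hyperplane $\{\ell_i=0\}$, and on all those which meet $B(x_0,R)$. Let $x\in\Phi(V\cap\Omega)$ satisfy $\delta(x)\ge\mu^{-L}$ and $|x-x_0|=Re^{-t}$ with $t>1$. Then the ray from $x_0$ through $x$ contains a point $x'$ with $R/e\le|x'-x_0|<R$ and
\[
D(x')\le Ct^{C}\big(D(x)+\log\mu\big)+C\mu R,
\]
where $C$ depends only on $L$, $\Omega$, $A$ and the chart.
\end{Lemma}

\begin{proof}
In $B(x_0,R)$ the domain and the chambers are cones with vertex $x_0$. Put $\rho=Re^{-t/2}$, so that $\rho\ge|x-x_0|\ge\mu^{-L}$. We apply Lemma \ref{power} to $F$ in the ball of centre $(0,x_0)$ and radius $\rho$, rescaled to $B_1$. The point $(0,x)$ becomes a point $X$ with $|X|=e^{-t/2}\le e^{-1/2}$. We obtain a holomorphic function $g$ on $|\theta|<\theta_0$, bounded by $M=\mu^Ce^{\mu\rho}$. For $\theta\ge0$, $g(\theta)$ is the value of $f$ at the point of the ray at distance $Re^{-(1-\theta/2)t}$ from $x_0$.

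By the two constants theorem, $|g(0)|\le M\max_{[\theta_0/4,\theta_0/2]}|g|^\gamma$ for an absolute $\gamma\in(0,1)$. Set $q=1-\theta_0/8$. We have found a point $x_1$ of the ray, at distance $Re^{-t_1}$ from $x_0$ with $0<t_1\le qt$, such that
\[
D(x_1)\le\gamma^{-1}\big(D(x)+C\log\mu+\mu Re^{-t/2}\big).
\]
The distances to the hyperplanes through $x_0$ increase along the ray, so the step can be repeated with the same constants. We get $t=t_0>t_1>\dots$, and we stop at the first $J$ with $t_J\le1$. Then $t_{J-1-l}\ge q^{-l}$ for $0\le l<J$, and in particular $\gamma^{-J}\le Ct^C$. Therefore
\[
D(x_J)\le Ct^C\big(D(x)+\log\mu\big)+\mu R\sum_{l\ge0}\gamma^{-l-1}e^{-q^{-l}/2}.
\]
The series converges, and we take $x'=x_J$.
\end{proof}

We now choose a starting point. By Sobolev's inequality, $\|f\|_{L^p}\le C\mu$ for some $p>2$. The union over the charts of the sets $\Phi^{-1}\{|x|<1/4,\ \delta(x)<\mu^{-L}\}$ has measure at most $C\mu^{-L}$. By H\"older's inequality, it carries at most half of $\int |f|^2$ if $L$ is a large constant. Hence in some chart there is a point $x_1$ of the domain with
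\[
|x_1|<1/4,\qquad\delta(x_1)\ge\mu^{-L},\qquad D(x_1)\le C.
\]

We claim that for $j=1,\dots,m+1$ the chamber of $x_1$ contains a point $x_j$ such that, with constants $C_j$ independent of $f$ and $\mu$:
\begin{enumerate}
\item[(a)] $|x_j|\le\frac14+\frac{j-1}{4(m+1)}$ and $\delta(x_j)\ge\mu^{-C_j}$;
\item[(b)] at least $j$ of the numbers $|\ell_i(x_j)|$ do not exceed $C_j\delta(x_j)$;
\item[(c)] $D(x_j)\le C_j\big(\mu\delta(x_j)+(1+\log\mu)^{C_j}\big)$.
\end{enumerate}
This is true for $j=1$. Assume it for some $j\le m$, and write $\delta=\delta(x_j)$. Relabel the linear forms so that the numbers $d_i=|\ell_i(x_j)|$ are nondecreasing; the last one is $d_{m+1}=1$. Let $x_0$ be the orthogonal projection of $x_j$ on $\{\ell_1=\dots=\ell_j=0\}$. There are finitely many such subspaces, so (b) gives
\[
\delta\le|x_j-x_0|\le C\delta.
\]
Set $R=d_{j+1}/(4(m+1))$. If $|x_j-x_0|\ge R/e$, then $d_{j+1}\le C\delta$ and we take $x_{j+1}=x_j$.

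Otherwise, the remaining hyperplanes do not meet $B(x_0,R)$, and we let $x_{j+1}$ be the point given by Lemma \ref{ray}. For $i\le j$ the number $d_i$ is multiplied by a factor comparable to $R/\delta$, so it becomes comparable to $R$. For $i>j$ it changes by at most $R$, so it remains at least $R$, and it is comparable to $R$ when $i=j+1$. Thus $\delta(x_{j+1})$ is comparable to $R$, and (a) and (b) follow. Since $\delta\le Re^{-t}$, we have $t\le C\log\mu$ and $t^C\mu\delta\le C'\mu R$. This gives (c).

For $j=m+1$, (b) says that $\delta(x_j)\ge1/C_j$, and (c) gives $D(x_j)\le C\mu$. The points of the domain with $|x|\le1/2$ and $\delta(x)\ge1/C_{m+1}$ form a compact set of regular points. The union of these sets over the charts is the required $\mathcal K$.\qed

\chapter{Observability and null controllability in the piecewise analytic case}\label{control}

Our first main result is the following.

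\begin{Theorem}\label{positive}
Assume Hypothesis \ref{PA}, and let $\omega\subset\Omega$ have positive measure. There exists $C>0$ such that
\begin{equation}\label{spectral}
\|f\|_{L^2(\Omega)}\le e^{C\mu}\|f\|_{L^2(\omega)}\qquad\text{for all }\mu\ge2,\ f\in\mathcal H_\mu.
\end{equation}
Moreover, for every $T>0$ and $u_0\in L^2(\Omega)$ there is a control $h$ such that the solution of \eqref{linear} satisfies $u(T)=0$ and
\[
\int_0^T\!\!\int_\Omega h^2\,dx\,dt\le Ce^{C/T}\int_\Omega u_0^2\,dx.
\]
\end{Theorem}

\begin{proof}
Let $f=\sum c_j\phi_j\in\mathcal H_\mu$ have norm one. This time we use
\[
F(s,x):=\sum c_j\mu_j^{-1}\sinh(\mu_js)\phi_j(x).
\]
It solves $F_{ss}+\dv(A\nabla F)=0$, with $F(0,\cdot)=0$ and $F_s(0,\cdot)=f$. Its $H^1$ norm on $(-2,2)\times\Omega$ is at most $e^{C\mu}$. Below, $C$ and $\gamma\in(0,1)$ may change from line to line.

Choose a ball $B_0$ such that $|\omega\cap B_0|>0$ and $3B_0$ consists of regular points. By interior analytic regularity for $F$, we have $|\partial^\beta f|\le e^{C\mu}\beta!C^{|\beta|}$ on $2B_0$. Parts 3 and 2 of Proposition \ref{small} give a fixed ball $B\subset(0,1)\times B_0$ with
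\[
\|F\|_{L^2(B)}\le e^{C\mu}\|f\|_{L^2(\omega)}^\gamma.
\]
The set $\Omega'$ of simple points is open and connected, and part 1 of Proposition \ref{small} applies at every point of $(-1,1)\times\Omega'$. Finitely many applications give the same bound on a fixed neighbourhood of $\{0\}\times\mathcal K$. By interior gradient estimates and Theorem \ref{escape},
\[
1\le e^{C\mu}\max_{\mathcal K}|F_s(0,\cdot)|\le e^{C'\mu}\|f\|_{L^2(\omega)}^\gamma.
\]
This proves \eqref{spectral}. The second statement follows from Proposition \ref{LRM} and duality.
\end{proof}

\chapter{Lack of null controllability in the piecewise smooth case}\label{counter}

Let $\T=\R/2\pi\mathbb Z$ and $D=\{x\in\R^2:|x|<1/4\}$. The map
\[
\Psi(x,z):=\big(\sqrt{1+2x_1}\cos z,\ \sqrt{1+2x_1}\sin z,\ x_2\big)
\]
is analytic and preserves volume. It sends $D\times\T$ onto a solid torus $\Omega\subset\R^3$. The three radii of $D$ with arguments $0$, $2\pi/3$ and $4\pi/3$ divide $\Omega$ into three cells, which meet along the circle $\mathcal E=\Psi(\{0\}\times\T)$. Our second main result concerns this partition.

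\begin{Theorem}\label{negative}
There exists a matrix $A$ on $\Omega$, satisfying Hypothesis \ref{PS} and of class $C^\infty$ up to the boundary of each of the three cells, with the following property. For every $T>0$ and every measurable $\omega\subset\Omega$ with $\overline\omega\cap\mathcal E=\emptyset$, problem \eqref{linear} is not null controllable.

More precisely, there are $\lambda_j\to\infty$ and $u_j\in H^1_0(\Omega)$, with supports shrinking to $\mathcal E$, such that
\begin{equation}\label{quasi}
\|u_j\|_{L^2(\Omega)}=1,\qquad\|\dv(A\nabla u_j)+\lambda_ju_j\|_{H^{-1}(\Omega)}\le e^{-\lambda_j^{5/4}}.
\end{equation}
The matrix $A$ agrees to infinite order on $\mathcal E$ with a fixed matrix $A_0$ satisfying Hypothesis \ref{PA}. It can be chosen arbitrarily close to $A_0$ in the $C^\infty$ topology of each closed cell.
\end{Theorem}

We first define $A_0$. We then build approximate eigenfunctions from a mode trapped near the edge and a family of wave packets around it. Finally we absorb the error into the coefficients.

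\section{The unperturbed medium}

Fix $\alpha=10^{-5}$ and $\kappa=e^{3\alpha/2}$. Divide the plane wedge
\[
W:=\{y=re^{i\theta}:r\ge0,\ 0\le\theta\le\alpha\}
\]
into three equal wedges $W_1,W_2,W_3$, in the order of increasing $\theta$. Let $\mathcal S$ be the surface obtained by identifying $re^{i\alpha}$ with $\kappa r$ for all $r\ge0$. We call the resulting half-line the \emph{seam}. On $\mathcal S\times\T$ we consider the measure $dy\,dz$ and the form
\[
\mathfrak q_0(v,\psi):=\int_{W\times\T}\big(\nabla_yv\cdot\nabla_y\psi+a\,v_z\psi_z\big)\,dy\,dz,\qquad
a:=\begin{cases}4&\text{on }W_1,\\ \frac12+r^2&\text{on }W_2,\\ 1&\text{on }W_3.\end{cases}
\]

To transfer this to $\Omega$, take vectors $v_0,v_1,v_2\in\R^2$ with arguments $0,2\pi/3,4\pi/3$ and lengths $c,\kappa c,c$, and set $v_3=\kappa v_0$. Let $\Pi$ be linear on each $W_i$, with $\Pi(e^{ij\alpha/3})=v_j$. It defines a homeomorphism of $\mathcal S$ onto $\R^2$. We choose $c$ so that $\kappa c^2\sin(2\pi/3)=\sin(\alpha/3)$; then $\Pi$ preserves area. Sobolev spaces on $\mathcal S$ are defined through $\Pi$. The maps $\Pi$ and $\Psi$ turn $\mathfrak q_0$ into $\int A_0\nabla v\cdot\nabla\psi$, and $(\Omega,A_0)$ satisfies (PA).

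We work on $\mathcal S\times\T$ until the end of the construction. In the coordinates $(\log r,\theta)$ the identification is a translation, so $\mathcal S\setminus\{0\}$ is a flat cylinder. From now on $\nabla$ and $\dv$, without subscripts, refer to $(\log r,\theta,z)$, and $d\nu=r^{-2}dy\,dz$ is the corresponding measure. For a number $\lambda$ chosen below, put
\[
Pv:=(\partial_{\log r}^2+\partial_\theta^2)v+r^2(a\,v_{zz}+\lambda v)=r^2(\Delta_yv+a\,v_{zz}+\lambda v).
\]
Away from the edge, if $v$ is $C^1$ in the cylinder coordinates and smooth on each closed cell, then
\begin{equation}\label{green}
\mathfrak q_0(v,\psi)-\lambda\int v\psi\,dy\,dz=-\int Pv\,\psi\,d\nu
\end{equation}
for compactly supported $\psi$, with no interface terms.

Near the seam we \emph{unfold} the surface, representing $y\in W_1$ by $\kappa^{-1}e^{i\alpha}y$. The equation $P(Ue^{ikz})=0$ then says that $U$ is $C^1$ and
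\begin{equation}\label{step}
\Delta U=(k^2-\lambda)U\ \text{ for }\theta<\alpha,\qquad\Delta U=\kappa^2(4k^2-\lambda)U\ \text{ for }\theta>\alpha.
\end{equation}

\section{The weight and the trapped mode}

Define
\[
\varrho:=re^{\eta(\theta)},\qquad\eta(\theta):=2\theta-\frac{\theta^2}{2\alpha}.
\]
Since $e^{\eta(\alpha)}=\kappa$, the function $\varrho$ is continuous on $\mathcal S$, and $r\le\varrho\le\kappa r$. The derivative $\eta'$ decreases from $2$ to $1$ across the wedge and jumps back to $2$ at the seam.

Let $N$ be a large integer. We set
\[
R_0:=N^{-3/10},\qquad R_1:=N^{-1/10},\qquad R_2:=N^{-1/40},\qquad\varepsilon_N:=\exp\big(-\tfrac12N^{1/50}\big),
\]
and we introduce the weight
\begin{equation}\label{weight}
\varphi:=N^{7/10}\log(N\varrho)+N^4\varrho^{40}.
\end{equation}
Writing $\varphi=G(\log\varrho)$, we have $G'\ge N^{7/10}$ and $0\le G''\le40\,G'$. Moreover $G'\le CN^3$ when $\varrho\le3R_2$.

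Constants are independent of $N$, and $o(1)$ refers to $N\to\infty$, uniformly in the other parameters. For a positive function $E$, the notation $v\preceq E$ means that for every $j$ the derivatives of $v$ of order at most $j$, on each closed cell, are bounded by $C_jN^{C_j}E$.

Let $\lambda$ be the first Dirichlet eigenvalue of $-\Delta_y+N^2a$ on $\{\varrho<1\}\subset\mathcal S$. Let $U_0>0$ be its eigenfunction, with $\max U_0=1$. Then $U_0e^{iNz}$ is a weak solution of the eigenvalue equation for $\mathfrak q_0$, also across the edge.

\begin{Lemma}\label{core}
For large $N$ we have $N^2/2\le\lambda\le N^2/2+CN$, and:
\begin{enumerate}
\item $U_0$ is $C^1$ and $U_0\preceq U_0$ on $\{R_0/4\le\varrho\le1/2\}$;
\item $U_0\ge e^{-\varphi}$ on $\{R_0/4\le\varrho\le R_0\}$;
\item $U_0\le\varepsilon_Ne^{-\varphi}$ on $\{R_1\le\varrho\le2R_1\}$;
\item $\|U_0\|_{L^2(\{\varrho<R_0/4\})}\ge c/N$ and $\|U_0\|_{H^1}\le CN$.
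\end{enumerate}
\end{Lemma}

\begin{proof}
On $\{\varrho<1\}$ we have $a\ge(1+r^2)/2$, which gives the lower bound for $\lambda$. A test function supported in $W_2$ at scale $N^{-1/2}$ gives the upper bound. Hence
\begin{equation}\label{well}
N^2a-\lambda\ge\tfrac12N^2r^2-CN.
\end{equation}
By the maximum principle, $U_0$ attains its maximum at a point with $r\le CN^{-1/2}$.

In the variable $\Pi(y)$ the equation is uniformly elliptic, with a potential of size $O(N^2)$. So Harnack's inequality holds on balls of radius $1/N$, with a fixed constant. This gives the lower bound in 4, while the upper bound is the energy identity. Statement 1 follows from Harnack's inequality and regularity at scale $1/N$: in unfolded coordinates the equation is $\Delta U_0=VU_0$, with $V$ smooth up to each side of at most one straight line.

A chain of Harnack balls gives $U_0\ge\exp(-CNR_0)=\exp(-CN^{7/10})$ for $\varrho\le R_0$. On the set in 2 we have $\varphi\ge\frac12N^{7/10}\log N$, so 2 follows.

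Finally, around a point with $R_1\le\varrho\le2R_1$ take an unfolded disc of radius $cR_1$. There $U_0\le1$ and, by \eqref{well}, $\Delta U_0\ge cN^2R_1^2U_0$. Comparison with the radial solution shows that, at the centre, $U_0\le C\exp(-cNR_1^2)=C\exp(-cN^{4/5})$. Since $\varphi\le N^{7/10}\log N+C$ at that point, we get 3.
\end{proof}

Choose a smooth cut-off $\chi_0:\mathcal S\setminus\{0\}\to[0,1]$, with derivatives bounded uniformly in $N$, equal to $1$ for $\varrho\le R_1$ and to $0$ for $\varrho\ge2R_1$. We put
\[
w_0:=\chi_0U_0e^{iNz}.
\]
By Lemma \ref{core}, $Pw_0$ is continuous, it is supported in $\{R_1\le\varrho\le2R_1\}$, and $Pw_0\preceq\varepsilon_Ne^{-\varphi}$.

\section{Wave packets}

The next lemma is the main step. It provides, at every point, an almost exact solution which nearly reaches the profile $e^{-\varphi}$ at that point and falls far below it nearby.

\begin{Lemma}\label{packet}
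For large $N$ and every $y^0\in\mathcal S$ with $R_0\le\varrho(y^0)\le2R_2$, there is a function $w=\widetilde U(y)e^{ikz}$, $k\in\mathbb Z$, with the following properties. It is $C^1$, smooth on each closed cell, and supported in $\{R_0/2<\varrho<3R_2\}$. The function $Pw$ is continuous, and
\[
w\preceq e^{-\varphi},\qquad Pw\preceq\varepsilon_Ne^{-\varphi},\qquad|\widetilde U(y^0)|\ge N^{-C}e^{-\varphi(y^0)}.
\]
The constants do not depend on $y^0$.
\end{Lemma}

\begin{proof}
Set
\[
\tau:=G'(\log\varrho(y^0)),\qquad\ell:=N^{1/100}\tau^{-1/2},\qquad S:=N^{1/50}.
\]
Since $\tau\ge N^{7/10}$, we have $S^2\ell=o(1)$ and $S\sqrt\tau=o(\tau)$. We call $y^0$ \emph{interior} if its angular distance from the seam exceeds $3\ell$.

\medskip
\emph{Step 1: coordinates and expansion of the weight.} After unfolding and rotating, write $y=r_0(1+t+in)$, with $r_0>0$ and real coordinates $(t,n)$. If $y^0$ is interior, we place it at $(0,0)$ and set $n_0=0$. Otherwise we let the seam be $\{n=0\}$ and place $y^0$ at $(0,n_0)$, with $|n_0|\le4\ell$. If $y^0$ lies on the seam, we assign it to either side. Put $m=n-n_0$.

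On the side of $y^0$, with $\eta'\in[1,2]$ evaluated at the origin from that side,
\[
\log\varrho=\text{const}+t+\eta'n+\frac{n^2-t^2}{2}-\eta'tn-\frac{n^2}{2\alpha}+O(|t|^3+|n|^3).
\]
Hence the gradient $(p,q)$ of $\varphi$ at $y^0$ satisfies $p=(1+o(1))\tau$ and $q=(\eta'+o(1))\tau$. By Taylor's formula and the bound $G''\le40G'$,
\begin{equation}\label{taylor}
\varphi(t,n)\le\varphi(y^0)+pt+qm+\tau\Big(200(t^2+m^2)-\frac{m^2}{2\alpha}\Big)
\end{equation}
for $|t|,|m|\le5\ell$, on the closed side of $y^0$. Near the seam we also have
\begin{equation}\label{kink}
\varphi(t,n)-\varphi(t,0)=\begin{cases}(1+o(1))\tau n,&n\le0,\\(2+o(1))\tau n,&n\ge0.\end{cases}
\end{equation}

\medskip
\emph{Step 2: choice of $k$.} On the side of $y^0$ we shall solve $U_{tt}+U_{nn}=VU$, with a constant $V$. If $y^0$ is interior we take $k=0$. Then $a$ does not appear in the equation, and $V=-r_0^2\lambda$.

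Otherwise, by \eqref{step}, the constants for $n<0$ and $n>0$ are
\[
V_-=r_0^2(k^2-\lambda),\qquad V_+=r_0^2\kappa^2(4k^2-\lambda),
\]
and they satisfy
\begin{equation}\label{jump}
V_+\ge4\kappa^2V_-.
\end{equation}
Let $V$ be the one on the side of $y^0$, and let $k\ge0$ be the largest integer for which $V\le p^2+q^2$. Then $r_0k\le C(\tau+r_0N)$. Hence $k\le N^C$ and
\[
0\le p^2+q^2-V\le Cr_0^2(k+1)\le C(\tau+N)=o(\tau^2).
\]

In all cases, define $\xi\ge0$ by $V=(1-\xi^2)(p^2+q^2)$, and set
\[
\zeta_0:=-p+i\xi q,\qquad\sigma_0:=q+i\xi p,\qquad c_0:=\zeta_0/\sigma_0.
\]
Then $\zeta_0^2+\sigma_0^2=V$, $|\sigma_0|\ge\tau/2$ and $|c_0|\le\max\{p/q,q/p\}\le3$. If $y^0$ is not interior, then $\xi=o(1)$.

\medskip
\emph{Step 3: the incident wave.} For complex $|s|<2S$ let
\[
\zeta(s):=\zeta_0+is\sqrt{1000\,\tau},\qquad\sigma(s):=\sqrt{V-\zeta(s)^2},\quad\sigma(0)=\sigma_0.
\]
Since $\zeta-\zeta_0=o(\tau)$, the root is holomorphic, and $\sigma=\sigma_0-c_0(\zeta-\zeta_0)+O(S^2)$. The functions $I_s(t,n):=e^{\zeta t-\sigma m}$ solve the equation on the side of $y^0$. For $|t|,|m|\le5\ell$,
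\[
I_s=e^{\zeta_0t-\sigma_0m+sZ}\,e^{O(S^2\ell)},\qquad Z:=i\sqrt{1000\,\tau}\,(t+c_0m),
\]
and $|Z|\le CN^{1/100}\le S/4$. Since $\Re(t+c_0m)^2\ge t^2/2-27m^2$, we have
\[
\Re(Z^2)/2\le-250\,\tau t^2+13500\,\tau m^2.
\]
We combine this with Lemma \ref{gauss}, with \eqref{taylor} and with $1/(2\alpha)=50000$. For every bounded holomorphic $H$ on $|s|<2S$ we obtain, on the closed side of $y^0$,
\begin{equation}\label{peak}
e^{-\varphi(y^0)}\Big|\int_{-S}^Se^{-s^2/2}I_s(t,n)H(s)\,ds\Big|\le Ce^{-\varphi(t,n)-\tau(t^2+m^2)}\sup|H|.
\end{equation}

\medskip
\emph{Step 4: crossing the seam.} We complete $I_s$ to an exact solution $J_s$, holomorphic in $s$. If $y^0$ is interior, $J_s=I_s$. Otherwise $\zeta=-(1+o(1))\tau$, and there are two cases.

Suppose that $y^0$ is on the side $n\le0$. Then $\sigma=(1+o(1))\tau$ and $V_-=(2+o(1))\tau^2$. By \eqref{jump}, $V_+\ge(8-o(1))\tau^2$. Thus the principal root $\sigma_+:=\sqrt{V_+-\zeta^2}$ satisfies
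\[
\Re\sigma_+\ge\tfrac52\tau,\qquad\arg\sigma_+=o(1),\qquad|\sigma_+|\le N^C.
\]
With $\Gamma:=(\sigma-\sigma_+)/(\sigma+\sigma_+)$, define
\[
J_s:=\begin{cases}I_s(t,n)+I_s(t,0)\,\Gamma e^{\sigma n},&n\le0,\\ I_s(t,0)\,(1+\Gamma)e^{-\sigma_+n},&n\ge0.\end{cases}
\]
This function is $C^1$, and
\[
1-|\Gamma|^2=\frac{4\Re(\sigma\overline{\sigma_+})}{|\sigma+\sigma_+|^2}\ge N^{-C}.
\]

Suppose instead that $y^0$ is on the side $n\ge0$. Then $V_+=(5+o(1))\tau^2$, and \eqref{jump} gives $V_-\le(\frac54+o(1))\tau^2$. The number $\sigma_-^2:=V_--\zeta^2$ has real part at most $(\frac14+o(1))\tau^2$ and imaginary part $o(\tau^2)$. Hence $|\Re\sigma_-|\le(\frac12+o(1))\tau$. Define
\[
J_s:=\begin{cases}I_s(t,0)\Big(\cosh(\sigma_-n)-\sigma\dfrac{\sinh(\sigma_-n)}{\sigma_-}\Big),&n\le0,\\[2mm] I_s(t,n),&n\ge0.\end{cases}
\]
This function is also $C^1$, and the bracket is entire in $\sigma_-^2$.

In both cases each new term has the form $I_s(t,0)H(s,n)$, with $H$ holomorphic in $s$. Comparing the exponents just found with \eqref{kink}, we see that
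\[
|H(s,n)|\le N^Ce^{\varphi(t,0)-\varphi(t,n)}e^{-\tau|n|/4}.
\]
This inequality is where the anisotropic jump \eqref{jump} compensates for the kink of the weight.

\medskip
\emph{Step 5: conclusion.} Let $d^2=t^2+m^2$. On the disc $d\le2\ell$ define the exact solution
\[
U:=e^{-\varphi(y^0)}\int_{-S}^Se^{-s^2/2}J_s\,ds.
\]
Apply \eqref{peak} at $(t,n)$ to the incident wave and at $(t,0)$ to the new terms. Since $t^2+n_0^2+|n|/4\ge d^2/2$ on the disc, we get
\[
U\preceq e^{-\varphi-\tau d^2/2}.
\]
The bounds for derivatives follow in the same way, because differentiation produces terms of the same form, with additional factors of size at most $N^C$.

At the centre, $J_s(y^0)$ equals either $1$, or $1+\Gamma e^{2\sigma n_0}$ with $n_0\le0$. Its real part is at least $N^{-C}$, so $|U(y^0)|\ge N^{-C}e^{-\varphi(y^0)}$.

Finally let $\widetilde U=\chi(d/\ell)U$, where $\chi$ is smooth, equal to $1$ on $[0,1]$ and supported in $[0,2)$. Then $Pw$ involves only $U$, its first derivatives and derivatives of the cut-off, so it is continuous. It is supported where $d\ge\ell$, and there $e^{-\tau d^2/2}\le\varepsilon_N$.
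\end{proof}

\section{Absorbing the error into the coefficients}

Set
\[
E:=e^{-\varphi}+\chi_0U_0,\qquad\mathcal R:=\{R_0/2\le\varrho\le2R_2\}\times\T.
\]
On $\{R_0/4\le\varrho\le3R_2\}$, Lemma \ref{core} gives $w_0\preceq E$ and $|\nabla E|\le N^CE$. In order to divide by an approximate solution, we need one which does not vanish together with its gradient.

\begin{Lemma}\label{random}
For large $N$ there is a real function $u\in H^1(\mathcal S\times\T)$, supported in $\{\varrho<3R_2\}$, with $\|u\|_{L^2}\ge c/N$ and $\|u\|_{H^1}\le N^C$, such that:
\begin{enumerate}
\item for $\varrho<R_0/2$, $u$ is the real part of a multiple of $w_0$;
\item for $\varrho\ge R_0/4$, $u$ is $C^1$ and $u\preceq E$;
\item $Pu$ is continuous, it is supported in $\{\varrho>R_0/2\}$, and $Pu\preceq\varepsilon_Ne^{-\varphi}$;
\item $|u|+|\nabla u|\ge N^{-C}E$ on $\mathcal R$.
\end{enumerate}
\end{Lemma}

\begin{proof}
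Apply Lemma \ref{packet} at the points of an $N^{-C_1}$-net of $\{R_0\le\varrho\le2R_2\}$. We obtain functions $w_1,\dots,w_L$ with $L\le N^C$. If $C_1$ is large, the gradient bounds show that at each point of this annulus some $|w_l|$ is at least $N^{-C}e^{-\varphi}$. Together with part 2 of Lemma \ref{core}, this gives
\begin{equation}\label{cover}
\max_{0\le l\le L}|w_l|\ge N^{-C}E\qquad\text{on }\mathcal R.
\end{equation}
Let
\[
u:=\sum_{l=0}^L\big(g_l\Re w_l+g_l'\Im w_l\big),
\]
where the coefficients are independent and uniformly distributed on $[1,2]$. All the assertions except 4 hold for every value of the coefficients.

Cover $\mathcal R$ by at most $N^C$ cubes in the coordinates $(\log r,\theta,z)$, each contained in one closed cell and of side comparable to $N^{-C_2}$. If $C_2$ is large, then on each cube $E$ varies by a bounded factor. Moreover, by \eqref{cover}, one of the functions $\Re w_l$, $\Im w_l$, which we call $v$, satisfies $|v|\ge N^{-C}E$ on the whole cube.

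Write $u=gv+u'$, where $g$ is the coefficient of $v$, and fix all the other coefficients. Rescale the cube to $[0,1]^3$ and put $F=-u'/v$. Then $\|F\|_{C^4}\le N^C$ and $u/v=g-F$. If $|u|+|\nabla u|\le\epsilon E$ at some point of the cube, then
\[
|F-g|+|\nabla F|\le N^C\epsilon
\]
at that point. By Proposition \ref{sard}, applied to $N^{-C}F$, the set of such $g$ has measure at most $N^C\epsilon^{1/4}$. Summing over the cubes, the probability that $|u|+|\nabla u|\le\epsilon E$ somewhere in $\mathcal R$ is at most $N^C\epsilon^{1/4}$. This is less than one if $\epsilon=N^{-C_3}$ with $C_3$ large.
\end{proof}

\begin{Lemma}\label{absorb}
Let $u$ be as in Lemma \ref{random}. There are real functions $B_N,\beta_N\preceq\varepsilon_N$, supported in $\mathcal R$, such that for every $\psi\in H^1(\mathcal S\times\T)$,
\[
\Big|\mathfrak q_0(u,\psi)+\int B_N\nabla u\cdot\nabla\psi\,d\nu-\lambda\int(1+\beta_N)u\psi\,dy\,dz\Big|\le N^Ce^{-N^3}\|\psi\|_{L^2}.
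\]
\end{Lemma}

\begin{proof}
Let $\chi_1$ be a smooth cut-off with bounded derivatives, equal to $1$ for $\varrho\le R_2$ and supported in $\{\varrho<2R_2\}$. On $\mathcal R$ define
\[
b:=-\frac{\chi_1Pu}{u^2+|\nabla u|^2},\qquad B_N:=bu,\qquad\beta_N:=\frac{bu-\dv(b\nabla u)}{\lambda r^2},
\]
and extend these functions by zero. Both $b$ and $\nabla u$ are continuous and piecewise smooth, so the divergence has no singular part. By Lemma \ref{random}, $b\preceq\varepsilon_N/E$. Hence $B_N,\beta_N\preceq\varepsilon_N$. Moreover,
\[
\dv(B_N\nabla u)+\lambda r^2\beta_Nu=b\,(|\nabla u|^2+u^2)=-\chi_1Pu.
\]
Since $u$ is a weak solution near the edge, \eqref{green} shows that the quantity to be estimated equals $-\int(1-\chi_1)Pu\,\psi\,d\nu$. Where $\chi_1\ne1$, we have $\varphi\ge N^4R_2^{40}=N^3$ by \eqref{weight}. The claim follows.
\end{proof}

\section{Proof of Theorem \ref{negative}}

Choose large integers $N_1<N_2<\dots$, and denote by $\lambda_j$, $u_j$, $B_j$, $\beta_j$ the corresponding objects. Define
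\[
\mathfrak q(v,\psi):=\mathfrak q_0(v,\psi)+\sum_j\int B_j\nabla v\cdot\nabla\psi\,d\nu,\qquad\beta:=\sum_j\beta_j.
\]
In the variables $(y,z)$, the $j$-th term adds $B_j\operatorname{diag}(1,1,r^{-2})$ to the diffusion matrix. This matrix and $\beta_j$ are supported where $r\ge N_j^{-1}$, and each of their derivatives is smaller than any power of $N_j^{-1}$. Hence the sums are smooth on each closed cell and vanish to infinite order at $r=0$. They are as small as we wish in $C^\infty$ if $N_1$ is large.

We let $N_j$ grow so fast that:
\begin{itemize}
\item $3R_2(N_{j+1})<R_0(N_j)/2$, so that $u_j$ vanishes on the supports of the perturbations of index less than $j$;
\item the perturbations of index greater than $j$ have total supremum norm at most $e^{-N_j^3}$.
\end{itemize}
Lemmas \ref{random} and \ref{absorb} then give
\begin{equation}\label{almost}
\Big|\mathfrak q(u_j,\psi)-\lambda_j\int(1+\beta)u_j\psi\,dy\,dz\Big|\le N_j^Ce^{-N_j^3}\|u_j\|_{L^2}\|\psi\|_{H^1}.
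\end{equation}

By Lemma \ref{moser} in the Appendix, a change of variables $\Theta$ transforms $(1+\beta)\,dy\,dz$ into $dy\,dz$. It is a smooth diffeomorphism of each closed cell and fixes the interfaces pointwise. It agrees with the identity to infinite order on the edge, and it is close to the identity if $N_1$ is large. Transport $\mathfrak q$ by $\Theta$, $\Pi$ and $\Psi$. On $\Omega$ we obtain a form $\int A\nabla v\cdot\nabla\psi$, where $A$ has the stated regularity and the stated relation to $A_0$.

The supports of the transported functions, still called $u_j$, shrink to $\mathcal E$. We normalise them and discard finitely many. Since $\lambda_j\le N_j^2$, inequality \eqref{almost} gives \eqref{quasi}.

Finally, fix $T$ and $\omega$ as in the statement, and let $v_j(t)=e^{-t\mathcal A}u_j$. The difference $v_j(t)-e^{-\lambda_jt}u_j$ vanishes at $t=0$. It solves the equation with a source whose $H^{-1}$ norm is at most $e^{-\lambda_j^{5/4}}$. By the energy estimate,
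\[
\sup_{0\le t\le T}\|v_j(t)-e^{-\lambda_jt}u_j\|_{L^2(\Omega)}\le Ce^{-\lambda_j^{5/4}},
\]
with $C$ depending on $T$. For large $j$, $u_j$ vanishes on $\omega$. Therefore
\[
\|v_j\|_{L^2((0,T)\times\omega)}\le Ce^{-\lambda_j^{5/4}},\qquad\|v_j(T)\|_{L^2(\Omega)}\ge e^{-\lambda_jT}-Ce^{-\lambda_j^{5/4}}.
\]
So \eqref{obs} fails, and \eqref{linear} is not null controllable.\qed

\chapter{Final Comments}\label{final}

\noindent{\bf Comment 1.} The matrix $A_0$ is null controllable by Theorem \ref{positive}, while arbitrarily small piecewise smooth perturbations of it are not. Hence Theorem \ref{positive} cannot be proved by any estimate which is stable under small $C^k$ perturbations of the coefficients in each cell. The Carleman estimates for a single interface do have this stability.

\medskip
\noindent{\bf Comment 2.} The medium of Theorem \ref{negative} is approximately controllable from every nonempty open set $\omega$. Indeed, suppose that a free solution vanishes on $(0,T)\times\omega$. By analyticity in time, so does each of its spectral components $\phi$, with eigenvalue $\mu^2$. Part 1 of Proposition \ref{small}, applied to $e^{\mu s}\phi(x)$ along the connected set of simple points, gives $\phi=0$. Thus the obstruction differs from those of \cite{Pl} and \cite{KM}: unique continuation holds, but observability does not.

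\medskip
\noindent{\bf Comment 3.} The quasimodes are supported near $\mathcal E$, so the counterexample does not depend on the boundary conditions or on the medium away from the edge. It extends to every dimension $d\ge3$. One takes $\Omega\times(0,\pi)^{d-3}$ with the matrix $A\oplus I$, and multiplies $u_j$ by a product of sines.

\medskip
\noindent{\bf Comment 4.} The counterexample uses anisotropy twice, in the factor $\kappa\ne1$ and in the jump \eqref{jump}. Theorem \ref{positive} covers scalar coefficients which are piecewise analytic. We do not decide the case of scalar coefficients which are only piecewise smooth.

\appendix
\chapter{Removal of the heat capacity}

We use Moser's method \cite{Mo}, with a vector field which vanishes on the interfaces.

\begin{Lemma}\label{moser}
Let $\beta$ be compactly supported in $\mathcal S\times\T$ and smooth on each closed cell. Suppose that $|\beta|\le1/2$ and that $\beta$ vanishes to infinite order at $r=0$. Then there is a homeomorphism $\Theta$ of $\mathcal S\times\T$ which pushes $(1+\beta)\,dy\,dz$ forward to $dy\,dz$. It is a smooth diffeomorphism of each closed cell, it fixes the interfaces pointwise, and it agrees with the identity to infinite order at $r=0$. On each closed cell, $\Theta$ tends to the identity in $C^\infty$ when $\beta\to0$ in $C^\infty$ with support in a fixed compact set.
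\end{Lemma}

\begin{proof}
Consider one cell, $\theta_-\le\theta\le\theta_+$. Choose $\chi\in C_c^\infty(\theta_-,\theta_+)$ with integral one, and set $\bar\beta(r,z)=\int_{\theta_-}^{\theta_+}\beta\,d\theta$. Define a vector field $X$ by its cylindrical components
\[
X_r:=\frac{\chi(\theta)}{r}\int_0^r\bar\beta(r',z)\,r'\,dr',\qquad X_\theta:=r\int_{\theta_-}^\theta(\beta-\chi\bar\beta)\,d\theta',\qquad X_z:=0.
\]
Then $\dv_yX=\beta$, and $X=0$ for $\theta=\theta_\pm$. The field $X$ is smooth on the closed cell, has bounded derivatives, and vanishes to infinite order at $r=0$.

For $0\le s\le1$ let $\rho_s=1+(1-s)\beta$ and $Y_s=X/\rho_s$. Then
\[
\partial_s\rho_s+\dv_y(\rho_sY_s)=0.
\]
Hence the flow of $Y_s$ from $s=0$ to $s=1$ pushes $\rho_0\,dy\,dz$ forward to $dy\,dz$. The three flows fix the interfaces, so together they define a homeomorphism $\Theta$. The remaining properties follow from those of $X$ and from its linear dependence on $\beta$.
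\end{proof}

\end{document}
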